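\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\HH}{\mathbb H}\newcommand{\V}{\mathbb V}
\newcommand{\U}{\mathbb U}\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\dd}{\mathrm d}\newcommand{\e}{\mathrm e}\newcommand{\vv}{\varepsilon}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}\newcommand{\dv}{\operatorname{div}}
\allowdisplaybreaks

\title{\bf Uniqueness in Law for Degenerate Stochastic Power-Law Fluids and Other Non-Monotone SPDEs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A trace class additive noise of arbitrarily small intensity is shown to give uniqueness in law for power-law fluids without Newtonian viscosity, for $\frac52\le p\le6$ in dimension three and for all $p>2$ in dimension two. This covers the Smagorinsky model $p=3$, with arbitrary initial data and forces in the energy class. The result follows from a uniqueness criterion for variational SPDEs, proved by coupling two arbitrary weak solutions. The criterion also gives the optimal H\"older exponent for perturbations of non-linear monotone equations.
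\end{abstract}

\section{Introduction}

Ladyzhenskaya \cite{La} and Lions \cite{Li} began the mathematical theory of the power-law fluid equations
\begin{equation}\label{PL}
\partial_tu+(u\cdot\nabla)u+\nabla\pi=\dv\big(\nu_0Eu+\nu|Eu|^{p-2}Eu\big)+f,\qquad \dv u=0,
\end{equation}
where $p>2$, $\nu>0$, $\nu_0\ge0$, and $Eu$ is the symmetric gradient (the full gradient in \cite{Li}). When $\nu_0>0$, solutions of finite energy are unique for $p\ge1+\frac d2$. For the stochastic equation, see \cite{TY,LR} for pathwise uniqueness in this range, \cite{LZ} for $d=3$ and $p\ge\frac{11}5$ with more regular data, and \cite{Br} for existence. All these uniqueness theorems use a viscosity that is bounded away from zero.

The case $\nu_0=0$ is the original law of Ostwald and de Waele, and for $p=3$ it is Smagorinsky's model without molecular viscosity. Lions \cite[Ch.~2, \S5]{Li} constructed solutions in this case and left their uniqueness open. Apart from conditional statements such as weak--strong uniqueness \cite{AF}, we know of no published uniqueness theorem in the energy class for $\nu_0=0$, with or without noise. There are two obstacles.
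\begin{enumerate}
\item[(i)] The difference $w=u-v$ of two solutions satisfies
\[
\tfrac12\tfrac{\dd}{\dd t}\|w\|_2^2+c\|\nabla w\|_p^p\le\|\nabla v\|_p\|w\|_{2p'}^2,\qquad p':=\tfrac p{p-1}.
\]
This dissipation has degree $p$ in $w$, so it cannot absorb the quadratic term when $w$ is small. Hence the estimate does not give the local monotonicity required in \cite{LR,RSZ}.
\item[(ii)] The convection term is too rough to lie in the range of a trace class noise, so Girsanov's theorem does not remove it. There is also no linear part, and hence no Ornstein--Uhlenbeck process to perturb as in \cite{Z}.
\end{enumerate}

We prove that a suitable additive noise nevertheless makes the degenerate equation well posed in law. The proof couples two solutions by shifting and reflecting their noises. Girsanov shifts of small cost were used for weak uniqueness by Kulik and Scheutzow \cite{KS}; see also \cite{BM}. Reflection coupling is due to Lindvall and Rogers \cite{LiR}, and in \cite{PW} it is applied to an additive part of the noise. From Wang \cite{W} we take the use of a sequence of couplings that need not converge, and the balancing of non-linear dissipation against reflected noise by a concave function. Han \cite{H} applied that coupling to weak uniqueness for the stochastic heat equation, and we use his test function $(\vv^2+\|w\|^2)^{\alpha/2}$.

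In \cite{KS,BM,H} a solution is compared with a well-posed approximating equation. Here two arbitrary solutions are coupled directly, by repeating the gluing of Yamada and Watanabe \cite{YW} along a time grid. Moreover, unlike in \cite{W}, the difference of the solutions need not lie in the range of the noise. This is essential in dimensions $d\ge2$.

Let $\V\subset\HH\subset\V^*$ be a Gelfand triple with $\V$ separable and reflexive. We write $\|\cdot\|$ for the norm of $\HH$, and $\la\cdot,\cdot\ra$ for both the inner product and the duality. Fix $T>0$ and $p\ge2$, and consider
\begin{equation}\label{E}
\dd X_t=A(t,X_t)\dd t+B(t,X_t)\dd W^{(1)}_t+Q\,\dd W^{(2)}_t,\qquad t\in[0,T].
\end{equation}
Here $A:[0,T]\times\V\to\V^*$ and $B:[0,T]\times\HH\to\mathscr L_{HS}(\HH)$ are Borel, and the Hilbert--Schmidt operator $Q$ is symmetric, non-negative and injective. A \emph{weak solution} from $x\in\HH$ consists of a filtered probability space, a cylindrical Brownian motion $(W^{(1)},W^{(2)})$ on $\HH^2$ for this filtration, and a continuous adapted $\HH$-valued process $X$ with $X_0=x$, such that almost surely
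\[
\int_0^T\big(\|X_t\|_\V^p+\|A(t,X_t)\|_{\V^*}^{p'}+\|B(t,X_t)\|_{HS}^2\big)\dd t<\infty
\]
and the integrated form of \eqref{E} holds in $\V^*$. We set $\|\cdot\|_\V=\infty$ outside $\V$ and $I_t(X)=\int_0^t\|X_s\|_\V^p\,\dd s$.

For $s>0$ define
\[
[w]_s=\sup_{\sigma>0}\sigma^{-1/s}\|1_{[0,\sigma]}(Q)w\|,\qquad \beta(p,s)=\frac{2sp}{p+2s}-1.
\]
Thus $[w]_s\le\|Q^{-1/s}w\|$, which is the $H^1$ norm when $Q=(1-\Delta)^{-s/2}$.

Section 2 states the results, and Section 3 builds the couplings. The uniqueness criterion is proved in Section 4 and the H\"older threshold in Section 5. Section 6 verifies the criterion for fluids and for $p$-Laplace systems.

\section{Main results}

Perturbations $F:\HH\to\HH$ and $B:\HH\to\mathscr L_{HS}(\HH)$ will be assumed to satisfy, for some $\gamma\in(0,1]$ and $C>0$,
\begin{equation}\label{Hol}
\|u-v\|\,\|F(u)-F(v)\|+\|B(u)-B(v)\|_{HS}^2\le C\|u-v\|^{1+\gamma},\qquad\|u-v\|\le1.
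\end{equation}
Such maps have at most linear growth, and $\gamma=1$ is the Lipschitz case.

\subsection{For power-law fluids}

Let $d\in\{2,3\}$, $p>2$, and let $D\subset\R^d$ be a smooth bounded domain. Let $\HH$ and $\V$ be the closures of the divergence-free fields in $C_c^\infty(D;\R^d)$ under $\|u\|=\|u\|_2$ and $\|u\|_\V=\|\nabla u\|_p$. Let $f\in L^{p'}(0,T;\V^*)$, and let $E$ be either the symmetric or the full gradient. The stochastic version of \eqref{PL} with $\nu_0=0$ is \eqref{E} with $B(t,u)=B(u)$ and
\begin{equation}\label{FL}
\la A(t,u),v\ra=-\nu\int_D|Eu|^{p-2}Eu:Ev-\int_D(u\cdot\nabla)u\cdot v+\la f(t)+F(u),v\ra.
\end{equation}
The main case is $F=0$, $B=0$. Let $\Lambda$ be the square root of the Stokes operator on $\HH$, and put
\[
s_*=\min\Big\{\frac p{p-2},\ \frac d2+\frac{p(2p-2-d)}{2(p-1)(p-2)}\Big\}.
\]
We assume one of the following conditions, for some $c_0>0$ and all $w\in\HH$.
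\begin{enumerate}
\item[$(Q1)$] $d=2$, or $d=3$ and $\frac52<p<6$; and $\|Qw\|\ge c_0\|\Lambda^{-s}w\|$ for a fixed $s\in(\frac d2,s_*)$.
\item[$(Q2)$] $d=3$, $p\in\{\frac52,6\}$, and $\|Qw\|\ge c_0\|\Lambda^{-3/2}\{\log(\e+\Lambda)\}^{-1}w\|$.
\end{enumerate}
The exponents $p$ in $(Q1)$ are exactly those for which $s_*>\frac d2$.

\begin{thm}\label{T1}
Assume either $(Q1)$ and \eqref{Hol} with $\gamma>\beta(p,s)$, or $(Q2)$ and \eqref{Hol} with $\gamma=1$. Then for every $x\in\HH$, equation \eqref{E} with drift \eqref{FL} has a weak solution from $x$. Its law on $C([0,T];\HH)$ is unique and is weakly continuous in $x$.
\end{thm}

\paragraph{Remark 2.1.} (1) The $j$-th eigenvalue of $\Lambda$ is at least $cj^{1/d}$. Hence, for every $c_0>0$,
\[
Q=c_0\Lambda^{-d/2}\{\log(\e+\Lambda)\}^{-1}
\]
is Hilbert--Schmidt. This one operator works for all $p>2$ if $d=2$, and for all $p\in[\frac52,6]$ if $d=3$. For the three-dimensional Smagorinsky model one may also take $Q=c_0\Lambda^{-s}$ with $\frac32<s<\frac94$.

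(2) The lower bound $\frac52$ is the one obtained in \cite{La,Li,TY} with non-degenerate viscosity. The theorem makes no assertion about pathwise uniqueness, about the equation without noise, or about $p>6$ in dimension three.

\subsection{For general equations}

The following condition replaces local monotonicity.
\begin{enumerate}
\item[$(A)$] There exist $L\ge1$, $\theta\ge0$, $s>0$, $r_0\in(0,\e^{-1}]$, $\beta\in(0,1)$ with $\beta\ge\beta(p,s)$, and a continuous non-decreasing function $\omega$ on $[0,r_0]$ with $\omega(0)=0$, such that
\begin{align*}
&\la A(t,u)-A(t,v),w\ra+\tfrac12\|B(t,u)-B(t,v)\|_{HS}^2\\
&\qquad\le k^2\rho^2\log\tfrac1\rho+k\,\omega(\rho)\|Qw\|+\theta\big\{\omega(\rho)\rho^{1+\beta}-[w]_s^p\big\}
\end{align*}
for all $t\in[0,T]$ and $u,v\in\V$ with $0<\rho\le r_0$. Here $w=u-v$, $\rho=\|w\|$ and $k=L(1+\|u\|_\V^{p/2}+\|v\|_\V^{p/2})$.
\end{enumerate}
If $\theta=0$, the last term is absent and any admissible $s,\beta$ may be used.

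\begin{thm}\label{T2}
Assume $(A)$. Then any two weak solutions of \eqref{E} from the same point have the same law on $C([0,T];\HH)$. Moreover, let $X$ and $X^j$ be weak solutions from $x$ and $x_j$. If $x_j\to x$ and $(I_T(X^j))_{j\ge1}$ is bounded in probability, then $X^j\to X$ in law.
\end{thm}

The next result shows that the exponent $\beta(p,s)$ cannot be lowered.

\begin{thm}\label{T3}
Let $p\ge2$ and $s>0$. Consider \eqref{E} with $A=A_0+F$, where for some $K\ge0$ and $\theta>0$,
\begin{equation}\label{Mon}
\la A_0(t,u)-A_0(t,v),u-v\ra\le K\|u-v\|^2-\theta[u-v]_s^p,\qquad u,v\in\V.
\end{equation}
\begin{enumerate}
\item[$(1)$] If \eqref{Hol} holds with $\gamma>\beta(p,s)$, then uniqueness in law holds.
\item[$(2)$] Let $\gamma\in(0,1)$ and $\gamma<\beta(p,s)$. Then there is such an equation, with $B=0$ and $F$ bounded and $\gamma$-H\"older, which has two solutions from $0$ whose laws are mutually singular at every positive time.
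\end{enumerate}
\end{thm}

\paragraph{Remark 2.2.} For semilinear equations, uniqueness in law with H\"older coefficients was studied in \cite{Z}, and a sharp threshold for singular drifts and cylindrical noise was found in \cite{LYL}. Theorem \ref{T3} needs no linear part. Its sharpness refers to the class \eqref{Mon}, and not to each operator in that class.

\section{Asymptotic couplings of weak solutions}

Fix two weak solutions, starting from $x$ and $y$. Adjoin to each an independent real Brownian motion $W^{(3)}$. Then $W=(W^{(1)},W^{(2)},W^{(3)})$ is a cylindrical Brownian motion on $\U=\HH\times\HH\times\R$, which we identify with its coordinates in $C([0,T];\R^{\mathbb N})$. Let $\mu$ and $\tilde\mu$ be the two joint laws of solution and noise. For $n\ge1$ put $t_j=jT/n$, and write $[t]=t_j$ for $t\in[t_j,t_{j+1})$.

\begin{prp}\label{P}
For $0\le j<n$, let the orthogonal operator $U_{t_j}$ on $\U$ and the vector $h_{t_j}\in\U$ be Borel functions of two paths on $[0,t_j]$. Assume that $\int_0^T\|h_{[t]}\|_\U^2\dd t\le\kappa$ for a constant $\kappa$. Then there is a filtered probability space $(\Omega,(\mathscr F_t),\PP)$ with a cylindrical Brownian motion $W$, continuous adapted processes $X,Y$, and a probability $\tilde\PP\sim\PP$, such that the following holds. Evaluate $U$ and $h$ along $(X,Y)$, and let
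\[
\dd\tilde W_t=U_{[t]}\dd W_t+h_{[t]}\dd t,\qquad\tilde W_0=0.
\]
\begin{enumerate}
\item[$(1)$] Under $\PP$, the pair $(X,W)$ has law $\mu$.
\item[$(2)$] Under $\tilde\PP$, $\tilde W$ is a cylindrical $(\mathscr F_t)$-Brownian motion and $(Y,\tilde W)$ has law $\tilde\mu$.
\item[$(3)$] Every event $\Gamma$ satisfies $|\PP(\Gamma)-\tilde\PP(\Gamma)|\le\frac12\sqrt\kappa$ and $\PP(\Gamma)^2\le\e^\kappa\,\tilde\PP(\Gamma)$.
\end{enumerate}
\end{prp}

\begin{proof}
Write $\Delta_jW=(W_t-W_{t_j})_{t\in[t_j,t_{j+1}]}$. Under $\mu$, let $K_j$ be a regular conditional law of $X|_{[t_j,t_{j+1}]}$ given $(X,W)|_{[0,t_j]}$ and $\Delta_jW$. Define $\tilde K_j$ from $\tilde\mu$ in the same way. The increments of the noise after time $t$ are independent of the solution and the noise up to $t$. This has two consequences, for $\mu$ and likewise for $\tilde\mu$.
\begin{enumerate}
\item[(a)] The law $\mu$ is obtained by sampling, for $j=0,\dots,n-1$, first $\Delta_jW$ from Wiener measure independently of the past, and then $X|_{[t_j,t_{j+1}]}$ from $K_j$.
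\item[(b)] For each $t\in[t_j,t_{j+1}]$, the law of $X|_{[t_j,t]}$ under $K_j$ agrees $\mu$-a.s.\ with a kernel depending only on $(X,W)|_{[0,t_j]}$ and $\Delta_jW|_{[t_j,t]}$.
\end{enumerate}

We construct $\PP$ by induction. Given $(X,Y,W)$ on $[0,t_j]$, sample an independent Wiener increment $\Delta_jW$. This determines $\Delta_j\tilde W$. Then sample the next pieces of $X$ and $Y$, conditionally independently, from
\[
K_j\big((X,W)|_{[0,t_j]},\Delta_jW\big)\quad\text{and}\quad\tilde K_j\big((Y,\tilde W)|_{[0,t_j]},\Delta_j\tilde W\big).
\]
By (a), assertion (1) holds. Set $\tilde\PP=\mathscr E\,\PP$, where
\[
\mathscr E=\prod_{j<n}\exp\Big[-\la U_{t_j}^*h_{t_j},W_{t_{j+1}}-W_{t_j}\ra_\U-\frac T{2n}\|h_{t_j}\|_\U^2\Big].
\]
The $j$-th factor depends only on the past up to $t_j$ and on $\Delta_jW$, and has conditional mean one given that past. By the Cameron--Martin formula and orthogonal invariance, under $\tilde\PP$ the increment $\Delta_j\tilde W$ has Wiener law and is independent of the past. The kernels used to sample $X$ and $Y$ are unchanged. So (a) shows that $(Y,\tilde W)$ has law $\tilde\mu$ under $\tilde\PP$.

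Since $\PP\sim\tilde\PP$, property (b) holds $\PP$-a.s.\ for both kernels. Thus the conditional law of $(X,Y)|_{[t_j,t]}$, given the past up to $t_j$ and $\Delta_jW$, does not involve the increments of $W$ after $t$. These increments are therefore independent of $(X,Y,W)|_{[0,t]}$. Hence $W$ is a Brownian motion for the augmented filtration $(\mathscr F_t)$ of $(X,Y,W)$. The theorems of Girsanov and L\'evy now complete the proof of (2).

Finally, $\E\log\mathscr E^{-1}\le\kappa/2$ and $\tilde\E\,\mathscr E^{-2}=\E\,\mathscr E^{-1}\le\e^\kappa$. So (3) follows from the Pinsker and Cauchy--Schwarz inequalities.
\end{proof}

Now assume $(A)$. Fix $M\ge1$, $r\in(0,r_0]$, and a constant $\sigma_0\ge0$ to be chosen in Lemma \ref{LG}. Put $\sigma(\rho)=\sigma_0(\rho\wedge1)^{(1+\beta)/2}$ and
\[
\eta(w)=\omega(\|w\|\wedge r)\frac{Qw}{\|Qw\|},\qquad
\zeta(w)=\big(Q\wedge\sigma(\|w\|)\big)\frac w{\|w\|},\qquad\eta(0)=\zeta(0)=0,
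\]
where $Q\wedge\sigma$ is defined by spectral calculus. Both maps are bounded and continuous on $\HH$, and $\|Q^{-1}\zeta(w)\|\le1$. Hence
\[
\mathbf n(w)=\Big(0,\ \tfrac12Q^{-1}\zeta(w),\ \sqrt{1-\tfrac14\|Q^{-1}\zeta(w)\|^2}\Big)
\]
is a unit vector of $\U$. Next, let
\[
a_t(X)=\|X_t\|_\V^{p/2}1_{\{X_t\in\V,\ I_t(X)<M\}},\qquad k_t=L\big(1+a_t(X)+a_t(Y)\big).
\]
Let $k^n_t=0$ for $t<t_1$. For $t\in[t_j,t_{j+1})$ with $j\ge1$, let $k_t^n$ be the mean of $k$ over $[t_{j-1},t_j]$. By Jensen's inequality,
\begin{equation}\label{CM}
\int_0^T(k^n_t)^2\dd t\le\int_0^Tk_t^2\,\dd t\le C_M:=3L^2(T+2M).
\end{equation}
Writing $Z=X-Y$, we apply Proposition \ref{P} with
\[
U_{t_j}=\mathrm{Id}-2\,\mathbf n(Z_{t_j})\otimes\mathbf n(Z_{t_j}),\qquad
h_{t_j}=\big(0,k^n_{t_j}\eta(Z_{t_j}),0\big),\qquad\kappa=\omega(r)^2C_M.
\]
The dependence of the resulting objects on $n$ is suppressed.

Being a solution is a property of the joint law of the process and its noise. So $X$ solves \eqref{E} with noise $W$ under $\PP$, and $Y$ solves it with noise $\tilde W$ under $\tilde\PP$. Since $\tilde W^{(1)}=W^{(1)}$ is a Brownian motion under both equivalent measures, its stochastic integrals are the same under both. Therefore, $\PP$-a.s.,
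\begin{equation}\label{Z}
\begin{split}
\dd Z_t={}&\big\{A(t,X_t)-A(t,Y_t)-k^n_tQ\eta(Z_{[t]})\big\}\dd t\\
&+\big(B(t,X_t)-B(t,Y_t)\big)\dd W^{(1)}_t+\zeta(Z_{[t]})\,\dd\xi_t.
\end{split}
\end{equation}
Here $\dd\xi_t=\la\mathbf n(Z_{[t]}),\dd W_t\ra_\U$ defines a real Brownian motion having zero covariation with $W^{(1)}$.

\begin{lem}\label{LD}
For fixed $M$, $r$ and $\sigma_0$, as $n\to\infty$,
\[
\delta_n:=\E\int_0^T\big(\|k^n_t\eta(Z_{[t]})-k_t\eta(Z_t)\|+\|\zeta(Z_{[t]})-\zeta(Z_t)\|\big)\dd t\longrightarrow0.
\]
\end{lem}

\begin{proof}
By \eqref{CM} the integral is bounded by a constant, so it suffices to prove convergence in probability. The law of $X$ under $\PP$ and the law of $Y$ under $\tilde\PP$ do not depend on $n$. By the second bound in Proposition \ref{P}(3), the laws of $Z$ under $\PP$ are thus tight in $C([0,T];\HH)$. A compact set of paths is equicontinuous and has compact range, and on this range $\eta$ and $\zeta$ are uniformly continuous. Hence
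\[
\sup_{t<T}\big(\|\eta(Z_{[t]})-\eta(Z_t)\|+\|\zeta(Z_{[t]})-\zeta(Z_t)\|\big)\to0\quad\text{in probability}.
\]
The delayed means of any function in $L^2(0,T)$ converge to it in $L^2(0,T)$. Apply this to $a(X)$ under $\PP$ and to $a(Y)$ under $\tilde\PP$, and use Proposition \ref{P}(3) again. This gives $\|k^n-k\|_{L^2(0,T)}\to0$ in $\PP$-probability, and the lemma follows.
\end{proof}

\section{Proof of Theorem \ref{T2}}

The shift $\eta$ will cancel the term $k\omega(\rho)\|Qw\|$ in $(A)$, and the reflection $\zeta$ will control the last term. Put $\alpha=1-\frac\beta2$. For $\vv>0$ and $\rho=\|w\|\le r_0$, define
\[
G_\vv(w)=\theta\big\{\omega(\rho)\rho^{1+\beta}-[w]_s^p\big\}+\frac12\|\zeta(w)\|^2-\frac{(2-\alpha)\la w,\zeta(w)\ra^2}{2(\vv^2+\rho^2)}.
\]

\begin{lem}\label{LG}
There exist $\sigma_0,C_0\ge0$ and $r_1\in(0,r_0\wedge\e^{-3}]$, depending only on the data in $(A)$, such that $G_\vv(w)\le C_0\vv^{1+\beta}$ for all $\vv>0$ and $\|w\|\le r_1$.
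\end{lem}

\begin{proof}
If $\theta=0$, take $\sigma_0=0$. Otherwise choose $\lambda\in(0,1)$, then $\sigma_0$, and then $r_1$, such that
\[
\Big(1+\frac\beta2\Big)\frac{(1-\lambda)^2}{1+\lambda^2}\ge1+\frac\beta4,\qquad
\sigma_0^{2+p/s}=\theta\lambda^p,\qquad\theta\omega(r_1)\le\frac{\beta\sigma_0^2}8.
\]
Let $0<\rho\le r_1$ and $\sigma=\sigma(\rho)$. Then $\theta\omega(\rho)\rho^{1+\beta}\le\beta\sigma^2/8$ and $\|\zeta(w)\|\le\sigma$. With $z=(1-Q/\sigma)^+w/\rho$ we have
\[
\zeta(w)=\sigma\Big(\frac w\rho-z\Big),\qquad\|z\|\le\frac{\sigma^{1/s}[w]_s}\rho.
\]

If $\|z\|\ge\lambda$, then
\[
\theta[w]_s^p\ge\theta\lambda^p\rho^p\sigma^{-p/s}=\sigma^2\rho^{\,p-(1+\beta)(p+2s)/(2s)}\ge\sigma^2,
\]
because $\beta\ge\beta(p,s)$ and $\rho\le1$. So $G_\vv(w)\le0$.

If $\|z\|<\lambda$ and $\vv\le\lambda\rho$, then $\la w,\zeta(w)\ra\ge(1-\lambda)\sigma\rho$, and
\[
G_\vv(w)\le\frac{\beta\sigma^2}8+\frac{\sigma^2}2-\Big(1+\frac\beta4\Big)\frac{\sigma^2}2=0.
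\]

In the remaining case $\rho<\vv/\lambda$, and $G_\vv(w)\le\sigma^2\le\sigma_0^2(\vv/\lambda)^{1+\beta}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $0<\vv<r\le r_1$ and $\|x-y\|\le\vv$, and use the coupling of Section 3. Put
\[
\rho_t=\|Z_t\|,\qquad R_t=(\vv^2+\rho_t^2)^{1/2},\qquad\Phi_t=R_t^\alpha,
\]
\[
\tau=T\wedge\inf\{t:\ \rho_t\ge r\ \text{ or }\ I_t(X)\vee I_t(Y)\ge M\}.
\]
Apply It\^o's formula for the square of the norm \cite{KR} to \eqref{Z}, and then the scalar It\^o formula. The quadratic variation of $\rho_t^2$ has density at least $4\la Z_t,\zeta(Z_{[t]})\ra^2$. So $\Phi$ is a continuous semimartingale whose drift is at most $\alpha R_t^{\alpha-2}$ times
\begin{align*}
&\la A(t,X_t)-A(t,Y_t),Z_t\ra+\tfrac12\|B(t,X_t)-B(t,Y_t)\|_{HS}^2-k^n_t\la\eta(Z_{[t]}),QZ_t\ra\\
&\qquad+\frac12\|\zeta(Z_{[t]})\|^2-\frac{(2-\alpha)\la Z_t,\zeta(Z_{[t]})\ra^2}{2R_t^2}.
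\end{align*}
For $t<\tau$, replace $k^n_t\eta(Z_{[t]})$ by $k_t\eta(Z_t)$ and $\zeta(Z_{[t]})$ by $\zeta(Z_t)$. Since $R_t\ge\vv$ and $\zeta$ is bounded, this changes the bound on the drift by at most $J_t\ge0$, where $\E\int_0^\tau J_t\,\dd t\le C_\vv\delta_n$ and $C_\vv$ is independent of $n$.

For almost every $t<\tau$, the number $k_t$ is the $k$ of $(A)$ at $(X_t,Y_t)$, and $\la\eta(Z_t),QZ_t\ra=\omega(\rho_t)\|QZ_t\|$. Also $R_t\le\e^{-2}$, so that $\Phi_t\le\e^{-1}$ and $\rho_t^2\log\frac1{\rho_t}\le R_t^2\log\frac1{R_t}$. By $(A)$ and Lemma \ref{LG}, the drift of $\Phi$ before $\tau$ is at most
\[
\alpha R_t^{\alpha-2}\Big\{k_t^2\rho_t^2\log\frac1{\rho_t}+G_\vv(Z_t)\Big\}+J_t
\le k_t^2\,\Phi_t\log\frac1{\Phi_t}+C_0\vv^{\beta/2}+J_t.
\]

The function
\[
\Psi_\vv(z)=\int_0^z\frac{\dd q}{q\log(1/q)+\vv^{\beta/2}}
\]
is increasing and concave on $[0,\e^{-1}]$, and $\Psi_\vv(\Phi_0)\le2\vv^{\alpha-\beta/2}\le2$. It\^o's formula, localization, Fatou's lemma and \eqref{CM} yield
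\[
\E\,\Psi_\vv(\Phi_\tau)\le2+C_M+C_0T+\vv^{-\beta/2}C_\vv\delta_n.
\]
Hence Lemma \ref{LD} gives
\[
\limsup_{n\to\infty}\PP(\rho_\tau\ge r)\le\frac{2+C_M+C_0T}{\Psi_\vv(r^\alpha)}.
\]

Let $g:C([0,T];\HH)\to[0,1]$ be $1$-Lipschitz. Outside the events $\{\rho_\tau\ge r\}$, $\{I_T(X)\ge M\}$ and $\{I_T(Y)\ge M\}$, we have $|g(X)-g(Y)|\le r$. Apply the first bound in Proposition \ref{P}(3) to $g(Y)$ and to the last of these events, and let $n\to\infty$. We obtain
\begin{equation}\label{ST}
\begin{split}
|\mu(g)-\tilde\mu(g)|\le{}&r+\omega(r)\sqrt{C_M}+\mu(I_T\ge M)+\tilde\mu(I_T\ge M)\\
&+\frac{2+C_M+C_0T}{\Psi_\vv(r^\alpha)}.
\end{split}
\end{equation}
By monotone convergence, $\Psi_\vv(r^\alpha)\to\infty$ as $\vv\to0$. If $x=y$, let $\vv\to0$, then $r\to0$, and then $M\to\infty$. This gives $\mu(g)=\tilde\mu(g)$, which proves uniqueness in law. For the second assertion, apply \eqref{ST} to $X$ and $X^j$, and take $\limsup_{j\to\infty}$ before the same three limits.
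\end{proof}

\section{Proof of Theorem \ref{T3}}

(1) Choose $\beta\in(0,\gamma)$ with $\beta\ge\beta(p,s)$. By \eqref{Hol} and \eqref{Mon}, condition $(A)$ holds with $\omega(\rho)=C\rho^{\gamma-\beta}$. So Theorem \ref{T2} applies.

(2) Let $\HH=\ell^2$, $\|u\|_\V^p=\sum_{i\ge1}2^{ip}|u_i|^p$, and
\[
(Qu)_i=2^{-is}u_i,\qquad A_0(u)_i=-2^{ip}|u_i|^{p-2}u_i.
\]
For $w=u-v$ we have $\la A_0(u)-A_0(v),w\ra\le-2^{2-p}\|w\|_\V^p$. Since $|w_i|\le2^{-i}\|w\|_\V$, we also have $[w]_s\le2\|w\|_\V$. Thus \eqref{Mon} holds. Put
\[
b_i=2^{-ip/(p-1-\gamma)},\qquad\tau_i=b_i^{1-\gamma},\qquad N=4^{p-1}+7,\qquad\varphi(z)=(z-2)^+\wedge1,
\]
and let $F(u)_i=Nb_i^\gamma\varphi(u_{i+1}/b_{i+1})$. As $(b_i)$ is geometric and $\gamma\in(0,1)$, the map $F$ is bounded and
\[
\|F(u)-F(v)\|^2\le N^2\sum_ib_i^{2\gamma}\min\{1,\|w\|^2b_{i+1}^{-2}\}\le C\|w\|^{2\gamma}.
\]

(a) \emph{Construction of two solutions.} For $\iota\in\{0,1\}$ and $m\ge1$, replace $\varphi$ by the constant $\iota$ in the coordinates $i\ge m$ of $F$. The modified map is Lipschitz, so by \cite{KR} there is a unique strong solution $X^{m,\iota}$ from $0$. Use scalar comparison and downward induction on the coordinate. It shows that each coordinate of $X^{m,0}$ increases with $m$, that each coordinate of $X^{m,1}$ decreases, and that all lie between those of $X^{1,0}$ and $X^{1,1}$.

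By dominated convergence, the limits $X^0$ and $X^1$ satisfy \eqref{E} coordinatewise. The process $F(X^\iota_t)$ is bounded in $\HH$ and progressively measurable. The monotone equation with this given forcing has a solution by \cite{KR}. Its coordinates satisfy the same scalar equations as those of $X^\iota$, so it equals $X^\iota$. Thus $X^0$ and $X^1$ are solutions in the sense of Section 1.

(b) \emph{The laws are singular.} The rescaled coordinate $z_t=(X^{m,\iota}_{\tau_it})_i/b_i$ satisfies
\[
\dd z_t=\big(-|z_t|^{p-2}z_t+N\phi_t\big)\dd t+\dd\xi^i_t,\qquad z_0=0,\quad t\le T/\tau_i.
\]
Here $\phi_t\in[0,1]$ is the corresponding value of $\varphi$, or the constant $\iota$ if $i\ge m$. The Brownian motion $\xi^i$ does not depend on $m$ or $\iota$, and has variance $2^{-2is}b_i^{-1-\gamma}$ per unit time. This variance decays geometrically in $i$ precisely because $\gamma<\beta(p,s)$, while $T/\tau_i$ grows only geometrically. By Gaussian tail bounds and the Borel--Cantelli lemma, there is an almost surely finite $i_0$ such that
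\[
|\xi^i_t-\xi^i_{t'}|\le1+|t-t'|,\qquad t,t'\le T/\tau_i,\quad i\ge i_0.
\]

Let $i\ge i_0$. Considering the last visit to $-1$ shows that $z\ge-2$. If $\phi\equiv0$, considering the last visit to $1$ shows that $z\le2$. If $\phi_t=1$ for $t\ge t_0$, then after $t_0$ the drift is at least $7$ while $z\le4$, and we claim that $z_t\ge3$ for $t\ge t_0+1$. Indeed, suppose $z_t<4$. If $z<4$ on $[t_0,t]$, then $z_t\ge-2+6(t-t_0)-1\ge3$. Otherwise the last visit to $4$ gives $z_t\ge3$.

Now $\varphi=0$ on $(-\infty,2]$ and $\varphi=1$ on $[3,\infty)$. Downward induction on $i$, followed by $m\to\infty$, gives for all $i\ge i_0$
\[
(X^0_t)_i\le2b_i\quad(t\le T),\qquad(X^1_t)_i\ge3b_i\quad\Big(\sum_{j\ge i}\tau_j\le t\le T\Big).
\]
Since $\sum_j\tau_j<\infty$, for every $t\in(0,T]$ the Borel set $\{u:\limsup_iu_i/b_i\le2\}$ has probability one for $X^0_t$ and zero for $X^1_t$.\qed

\section{Applications to specific models}

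For existence we use \cite[Corollary 2.7]{RSZ}. It provides a weak solution from every $x\in\HH$ under the following conditions: the embedding $\V\subset\HH$ is compact; $B$ is continuous on $\HH$ with linear growth; $-A(t,\cdot)$ is hemicontinuous and pseudo-monotone; and for some $\psi\in L^1(0,T)$ and $c,C>0$,
\begin{equation}\label{EX}
\begin{split}
\la A(t,u),u\ra&\le\psi(t)(1+\|u\|^2)-c\|u\|_\V^p,\\
\|A(t,u)\|_{\V^*}^{p'}&\le\big(\psi(t)+C\|u\|_\V^p\big)(1+\|u\|^C).
\end{split}
\end{equation}
The third condition holds when $-A(t,\cdot)$ is the sum of a continuous monotone map and a map that is sequentially continuous from the weak to the norm topology. By It\^o's formula and Gronwall's lemma, every solution then satisfies $\E I_T(X)\le C(1+\|x\|^2)$. So, once $(A)$ holds, Theorem \ref{T2} gives both uniqueness of the law and its continuity in $x$.

\subsection{Stochastic power-law fluids}

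We use the notation of \S2.1 and put $\chi=1+\frac d2-\frac dp$. By Giga's results on the Stokes operator \cite{G}, we have $\|\Lambda w\|_p\le C\|w\|_\V$ for $w\in\V$, and the imaginary powers $\Lambda^{\mathrm iy}$ have norm at most $C\e^{C|y|}$ on solenoidal $L^p$ fields.

\begin{lem}\label{LI}
Let $s,a,c>0$ satisfy $a+c\le2$ and
\begin{equation}\label{I1}
a\ge sc,\qquad a\chi-sc\ge\frac dp.
\end{equation}
Then $\|w\|_{2p'}^2\le C\|w\|_\V^a\,\|w\|^{2-a-c}\,\|\Lambda^{-s}w\|^c$ for all $w\in\V$.
\end{lem}

\begin{proof}
The function $z\mapsto\e^{z^2}\Lambda^{(1+s)z-s}w$ is bounded and continuous in $L^2$ on the strip $0\le\operatorname{Re}z\le1$, and analytic inside it. On the left edge its $L^2$ norm is at most $\|\Lambda^{-s}w\|$. On the right edge its $L^p$ norm is at most $C\|w\|_\V$. Complex interpolation at $z=s/(1+s)$ gives
\[
\|w\|_{q_0}^{1+s}\le C\|\Lambda^{-s}w\|\,\|w\|_\V^s,\qquad\frac{1+s}{q_0}=\frac12+\frac sp.
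\]
Let $\lambda=(a-sc)/2\in[0,1)$, and define $q_1\in[2,p]$ by
\[
\frac{2-2\lambda}{q_1}=\frac{(1+s)c}{q_0}+\frac{2-a-c}2.
\]
H\"older's inequality yields
\begin{equation}\label{q1}
\|w\|_{q_1}^{2-2\lambda}\le\|w\|_{q_0}^{(1+s)c}\|w\|^{2-a-c}\le C\|\Lambda^{-s}w\|^c\|w\|_\V^{sc}\|w\|^{2-a-c}.
\end{equation}
By \eqref{I1},
\[
\lambda\Big(\frac1p-\frac1d\Big)+\frac{1-\lambda}{q_1}=\frac12-\frac{a\chi-sc}{2d}\le\frac1{2p'}.
\]
Hence the Gagliardo--Nirenberg inequality gives $\|w\|_{2p'}\le C\|w\|_\V^{\lambda_0}\|w\|_{q_1}^{1-\lambda_0}$ for some $\lambda_0\in[0,\lambda]$, with $\lambda_0=0$ if $2p'\le q_1$. Since $\|w\|_{q_1}\le C\|w\|_\V$, we may replace $\lambda_0$ by $\lambda$. Squaring and using \eqref{q1} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Under $(Q2)$ put $s=\frac32$.

(a) \emph{Choice of exponents.} We find $a,c>0$ satisfying \eqref{I1} and
\begin{equation}\label{I2}
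b:=1-\frac ap-c\ge0,\qquad\delta:=c-\frac{a(p-2)}p\ge0,\qquad a+\frac{pc}2\le p-1.
\end{equation}
Then $2-a-c=2b+\delta\ge0$, so Lemma \ref{LI} applies.

Under $(Q1)$, let $a_0=\min\{2/p',p'\}$ and $c=a_0(p-2)/p$. For $a=a_0$ we have $b=1-a_0/p'$, $\delta=0$ and $a+pc/2=pa_0/2$, so \eqref{I2} holds. Since $s<p/(p-2)$, we have $a_0>sc$. We also claim that
\[
a_0\chi-sc=a_0\Big(\chi-\frac{s(p-2)}p\Big)>\frac dp.
\]
If $a_0=2/p'$, this says exactly that $s$ is less than the second entry in the definition of $s_*$. If $a_0=p'$, then $p(p-2)\ge2(p-1)$, and the left side exceeds
\[
p'(\chi-1)=\frac{d(p-2)}{2(p-1)}\ge\frac dp.
\]
Now keep $c$ fixed and take $a<a_0$ close to $a_0$. Then \eqref{I1} and \eqref{I2} hold, and $\delta>0$.

Under $(Q2)$, take
\[
(a,b,c)=\Big(\frac65,\frac7{25},\frac6{25}\Big)\ \text{ if }p=\frac52,\qquad
(a,b,c)=\Big(\frac12,\frac7{12},\frac13\Big)\ \text{ if }p=6.
\]
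Here $\chi=\frac{13}{10}$ and $\chi=2$ respectively. In both cases \eqref{I1} and \eqref{I2} hold, with $\delta=0$ and $b/c\ge\frac76$.

(b) \emph{Existence.} The viscous term in \eqref{FL} is continuous and dissipative. Since $\V\subset L^{2p'}$ is compact, the convection term and $F$ map weakly convergent sequences in $\V$ to norm convergent sequences in $\V^*$. The first line of \eqref{EX} follows from Korn's inequality and $\int_D(u\cdot\nabla)u\cdot u=0$. The second follows from $a\le p-1$ and
\[
\|(u\cdot\nabla)u\|_{\V^*}\le\|u\|_{2p'}^2\le C\|u\|_\V^a\|u\|^{2-a}.
\]
So weak solutions exist, and it remains to check $(A)$.

(c) \emph{Verification of $(A)$.} Let $w=u-v$, $\rho=\|w\|\in(0,\e^{-1}]$, $\ell=\log\frac1\rho\ge1$ and $K=1+\|v\|_\V$. For matrices $P,P'$ we have
\[
\big(|P|^{p-2}P-|P'|^{p-2}P'\big):(P-P')\ge2^{2-p}|P-P'|^p.
\]
Combine this with Korn's inequality, the identity $\int_D(u\cdot\nabla)w\cdot w=0$, and \eqref{Hol}. For some $\theta_0>0$, the left side of the inequality in $(A)$ is then at most
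\begin{equation}\label{F1}
-2\theta_0\|w\|_\V^p+K\|w\|_{2p'}^2+C\rho^{1+\gamma}.
\end{equation}
By \eqref{I2}, $pb+pc/2\ge1$ and $\frac ap+b+c=1$. As $K\ge1$, Lemma \ref{LI} and Young's inequality give
\begin{equation}\label{F2}
\begin{split}
K\|w\|_{2p'}^2&\le C\big(\|w\|_\V^p\big)^{a/p}\big(K^p\rho^2\ell\big)^b\big(K^{p/2}\rho^{\delta/c}\ell^{-b/c}\|\Lambda^{-s}w\|\big)^c\\
&\le\theta_0\|w\|_\V^p+CK^p\rho^2\ell+CK^{p/2}\rho^{\delta/c}\ell^{-b/c}\|\Lambda^{-s}w\|.
\end{split}
\end{equation}

Assume $(Q1)$. The last term of \eqref{F2} is at most $CK^{p/2}\rho^{\delta/c}\|Qw\|$. Since $1<s<p/(p-2)$, we have $\beta:=\beta(p,s)\in(0,1)$. Moreover, $z=1_{[0,\sigma]}(Q)w$ satisfies $\|Qz\|\le\sigma\|z\|$, and therefore
\[
\|z\|^2=\la z,w\ra\le\|\Lambda^{-s}z\|^{1/s}\|z\|^{1-1/s}\|\Lambda w\|\le C\sigma^{1/s}\|z\|\,\|w\|_\V.
\]
Hence $[w]_s\le C\|w\|_\V$. By \eqref{F1} and \eqref{F2}, condition $(A)$ holds with $L$ large, $\theta>0$ small, and $\omega(\rho)=C(\rho^{\delta/c}+\rho^{\gamma-\beta})$.

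Assume $(Q2)$. Splitting the spectrum of $\Lambda$ at $1/\rho$ gives
\[
\|\Lambda^{-3/2}w\|\le c_0^{-1}\log(\e+\rho^{-1})\|Qw\|+\rho^{5/2}\le C\ell\,\|Qw\|+\rho^2.
\]
Since $b/c\ge\frac76$ and $\gamma=1$, the expression \eqref{F1} is at most
\[
CK^p\rho^2\ell+CK^{p/2}\ell^{-1/6}\|Qw\|.
\]
So $(A)$ holds with $L$ large, $\theta=0$ and $\omega(\rho)=(\log\frac1\rho)^{-1/6}$.
\end{proof}

\subsection{Stochastic $p$-Laplace systems}

Let $d,m\ge1$, $p\ge2$, $s>\frac d2$, $\HH=L^2(\mathbb T^d;\R^m)$ and $\V=W^{1,p}(\mathbb T^d;\R^m)$. Consider
\begin{equation}\label{PS}
\dd u=\big\{\dv\big(|\nabla u|^{p-2}\nabla u+G(u)\big)-|u|^{p-2}u+g(u)\big\}\dd t+(1-\Delta)^{-s/2}\dd W^{(2)}_t.
\end{equation}

\begin{prp}
Let $g:\R^m\to\R^m$ and $G:\R^m\to\R^{m\times d}$ be globally H\"older continuous, with exponents $\gamma_1,\gamma_2\in(0,1]$. If
\[
\gamma:=\min\{\gamma_1,\ \gamma_2p'-1\}>\max\{\beta(p,s),0\},
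\]
then \eqref{PS} has a weak solution from every $x\in\HH$, and its law is unique. When $G=0$ one may take $\gamma=\gamma_1$.
\end{prp}

\begin{proof}
Since $g$ and $G$ have linear growth and $\V\subset\HH$ is compact, the existence result quoted above applies. Let $w=u-v$ and $\rho=\|w\|\le1$. By H\"older's and Young's inequalities, for some $\theta_0>0$,
\[
\la A(u)-A(v),w\ra\le-2\theta_0\|w\|_\V^p+C\rho^{\gamma_2}\|w\|_\V+C\rho^{1+\gamma_1}\le-\theta_0\|w\|_\V^p+C\rho^{1+\gamma}.
\]
As $[w]_s\le\|w\|_{H^1}\le C\|w\|_\V$, condition $(A)$ holds for any $\beta\in(0,\gamma)$ with $\beta\ge\beta(p,s)$.
\end{proof}

\paragraph{Example 6.1.} Let $m=1$, $d=p=3$, $G=0$ and $g(u)=|u|^\gamma$ with $\gamma\in(\frac12,1)$. Without noise, \eqref{PS} has infinitely many spatially constant solutions from $0$. Since $\beta(3,\frac32)=\frac12$, the noise restores uniqueness in law for every $s>\frac32$ close enough to $\frac32$.

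\end{document}
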